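\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\sT}{\mathsf T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
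\newcommand{\eps}{\varepsilon}
\newcommand{\tPhi}{\widetilde\Phi}
\newcommand{\tPsi}{\widetilde\Psi}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Duality for Pfaffian and symmetric determinantal varieties]
{Homological projective duality for Pfaffian and symmetric determinantal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kuznetsov conjectured that Pfaffian varieties have non-commutative
resolutions which are homologically projectively dual to one another.
Rennemo and Segal proved this for matrices of odd size. We prove it for
matrices of every size. The same argument determines the dual of a
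non-commutative resolution of the variety of symmetric matrices of rank
at most $a$, for every $a$. The proof uses an analogue of the Clifford action
that Buchweitz, Leuschke and Van den Bergh used to present their
non-commutative desingularization of a determinantal variety.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic zero and $V$
a vector space of dimension $n\ge2$. Fix a sign $\eps$. Put $W=\Sym^2V$
if $\eps=1$ and $W=\Wedge^2V$ if $\eps=-1$, so that $W$ has dimension
$N=n(n+\eps)/2$. With $R=\Sym W$ and $R'=\Sym W^\vee$, the dual
projective spaces $\PP=\Proj R$ and $\PP^\vee=\Proj R'$ parametrize
symmetric, respectively alternating, forms on $V$ and on $V^\vee$.

Fix an integer $a$ with $1\le a<n$ if $\eps=1$, and an even integer $a$
with $2\le a\le n-2$ if $\eps=-1$. Let $Z_a\subset\PP$ be the variety of
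forms of rank at most $a$. Define $b$ by
\[
 b\text{ is even}\qquad\text{and}\qquad a+b\in\{n+\eps,\ n+\eps+1\}.
\]
We call $(a,b)$ \emph{balanced} if $a+b=n+\eps$. For alternating forms
we have $a+b=2\lfloor n/2\rfloor$, and balanced means that $n$ is odd.

Choose spaces $S$ and $Q$ of dimensions $a$ and $b$ with non-degenerate
forms of sign $\eps$. Let $(G,G')$ be $(\mathrm O(S),\mathrm{Spin}(Q))$
if $\eps=1$ and $(\mathrm{Sp}(S),\mathrm{Sp}(Q))$ if $\eps=-1$. Put
\[
 X=\Hom(V,S),\qquad Y=\Hom(V^\vee,Q).
\]
Then $Z_a=\Proj K[X]^G$. We set $Z'_b=\Proj K[Y]^{G'}$. For $\eps=-1$
this is the Pfaffian variety of forms of rank at most $b$ in $\PP^\vee$.
For $\eps=1$ it is a double cover of the variety of forms of rank at
most $b$, except when $b=n+1$, where it is $\PP^\vee$ itself.

Let $L\subset Q$ be a maximal isotropic subspace. The spinor module
$\Delta=\Wedge(S\otimes L)$ of the orthogonal space $S\otimes Q$
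decomposes under $G\times G'$ as
\begin{equation}\label{eq:howe}
 \Delta=\bigoplus_{\lambda\in I}S_\lambda\otimes Q_\lambda,
\end{equation}
where the $S_\lambda$ are distinct irreducible $G$-modules and the
$Q_\lambda$ are distinct irreducible $G'$-modules. For $\eps=-1$ the
index set $I$ consists of the partitions in a box of size
$a/2\times b/2$. Define
\[
 A=\Bigl(K[X]\otimes\End\bigl(\textstyle\bigoplus S_\lambda\bigr)\Bigr)^{G},
 \qquad
 B=\Bigl(K[Y]\otimes\End\bigl(\textstyle\bigoplus Q_\lambda\bigr)\Bigr)^{G'}.
\]
Linear functions on $X$ and $Y$ are given degree $\frac12$, so that $R$
and $R'$ have their usual gradings. The algebras $A$ and $B$ determine
sheaves of algebras $\cA$ on $Z_a$ and $\cB$ on $Z'_b$. These are
non-commutative resolutions (Proposition~\ref{prop:resolution}), with
$\cB$ possibly twisted by a Brauer class when $\eps=1$. Such resolutions
were introduced for these varieties by Weyman and Zhao~\cite{WZ} and by
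\v Spenko and Van den Bergh~\cite{SVdB}. Write $\sA$ for the bounded
derived category of coherent left $\cA$-modules and $\sB$ for that of
coherent right $\cB$-modules. Our main result is the following.

\begin{main}\label{thm:A}
With the Lefschetz decompositions of Theorem~\ref{thm:B}, the category
$\sB$ over $\PP^\vee$ is homologically projectively dual to the category
$\sA$ over $\PP$.
\end{main}

For $\eps=-1$ this proves a conjecture of Kuznetsov~\cite{Kuz06,Kuz14},
who established it for $\Grass(2,6)$ and $\Grass(2,7)$. Rennemo and
Segal~\cite{RS} proved it for odd $n$, by way of a duality of gauge
theories proposed by Hori~\cite{Hori}, and obtained weaker statements
for even $n$. For $\eps=1$, a duality between symmetric determinantal
varieties and their double covers was suggested by Hori's work and by
that of Hosono and Takagi~\cite{HT1,HT2}. The case $a=1$ is Kuznetsov's
Veronese--Clifford duality~\cite{Kuz08}, and the case $a=2$ was treated
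by Rennemo~\cite{Ren}. As far as we know, Theorem~\ref{thm:A} is new in
general for alternating matrices of even size and for symmetric matrices
with $a\ge3$. For rectangular matrices the corresponding duality is due
to Bernardara, Bolognesi and Faenzi~\cite{BBF}.

Each summand in \eqref{eq:howe} has a parity $|\lambda|\in\{0,1\}$
inherited from the exterior algebra, and gives idempotents $e_\lambda$
in $A$ and $B$. The \emph{width} of a representation of a classical
group is the largest absolute value of a coordinate of one of its
weights; it is zero if the group has rank zero. Call $\lambda$
\emph{short} if $(a,b)$ is not balanced and $S_\lambda$ has width $b/2$.
Put
\[
 \ell_\lambda=\begin{cases}n(a-1)/2&\text{if $\lambda$ is short,}\\
 na/2&\text{otherwise,}\end{cases}
 \qquad\qquad \ell'_\lambda=N-\ell_\lambda .
\]

\begin{main}\label{thm:B}
Let $t$ range over $\frac{|\lambda|}2+\ZZ$. The objects $Ae_\lambda(t)$
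with $0\le t<\ell_\lambda$ form a full strong exceptional collection in
$\sA$, and the objects $e_\lambda B(-t)$ with $0\le t<\ell'_\lambda$
form one in $\sB$. Hence there are Lefschetz decompositions
\[
 \sA=\langle\sA_0,\sA_1(1),\dots,\sA_{m-1}(m-1)\rangle,\qquad
 \sB=\langle\sB_{m'-1}(1-m'),\dots,\sB_1(-1),\sB_0\rangle
\]
of lengths $m,m'<N$, with blocks
\[
 \sA_k=\bigl\langle Ae_\lambda(\tfrac{|\lambda|}2)\bigm|
 k+\tfrac{|\lambda|}2<\ell_\lambda\bigr\rangle,\qquad
 \sB_k=\bigl\langle e_\lambda B(-\tfrac{|\lambda|}2)\bigm|
 k+\tfrac{|\lambda|}2<\ell'_\lambda\bigr\rangle .
\]
Both are rectangular when $(a,b)$ is balanced.
\end{main}

Both theorems rest on a description of the minimal resolutions of the
simple modules. Let $\Sigma_\lambda$ be the one-dimensional module, over
$A$ or $B$ and on either side, which sits at $e_\lambda$ in degree zero.
Write $\Tor_*$ for the sum over all homological degrees.

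\begin{main}\label{thm:C}
For $\alpha,\beta\in I$ and every internal degree $t$ we have
\begin{align*}
 \Tor^A_*(\Sigma_\beta,\Sigma_\alpha)_t&\cong
 \bigl(\Tor^{R'}_*(e_\beta Be_\alpha,K)_t\bigr)^\vee,\\
 \Tor^B_*(\Sigma_\beta,\Sigma_\alpha)_t&\cong
 \bigl(\Tor^{R}_*(e_\beta Ae_\alpha,K)_t\bigr)^\vee .
\end{align*}
The first space vanishes for $t>\min(\ell_\alpha,\ell_\beta)$ and the
second for $t>\min(\ell'_\alpha,\ell'_\beta)$.
\end{main}

The method has a parallel in the paper~\cite{BLV} of Buchweitz, Leuschke and
Van den Bergh on rectangular matrices. They resolve a determinantal
variety by the endomorphism ring of a family of modules indexed by the
partitions in a box, and they control this ring through the resolutions
of its simples. In their Appendix all the modules are assembled into one
exterior algebra, with the help of an auxiliary vector space whose
dimension is the corank. A Clifford algebra acts on this exterior
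algebra and yields a presentation of the ring. Here $\Delta$ is the
exterior algebra and $Q$ is the auxiliary space. We give $Q$ a
determinantal variety of its own, and the Clifford action then becomes a
matrix factorization of the equation of the universal hyperplane.

For $\eps=-1$ this kernel is essentially the one used in~\cite{RS}, and
the isomorphisms in Theorem~\ref{thm:C} are a form of the affine duality
studied there. Our proof is different. We regard the Clifford algebra as
the enveloping algebra of a nilradical in an orthosymplectic Lie
superalgebra and compare central characters. This argument does not use
the Cohen--Macaulay property, so it applies equally to balanced and
unbalanced pairs. Lie algebra homology of oscillator modules has been
used in related ways by Enright and Willenbring~\cite{EW} and by Cheng,
Kwon and Wang~\cite{CKW}.

\medskip

The general theory of homological projective duality now applies to
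linear sections. For a subspace $E\subset W$, let $\sA_E$ and $\sB_E$ be
the derived base changes of $\sA$ and $\sB$ to the linear subspaces of
$\PP$ and $\PP^\vee$ given by $E^\perp$ and $E$.

\begin{main}\label{thm:D}
If $\dim E=r$ with $0<r<N$, there is a category $\sC_E$ such that
\begin{align*}
 \sA_E&=\langle\sC_E,\sA_r(1),\dots,\sA_{m-1}(m-r)\rangle,\\
 \sB_E&=\langle\sB_{m'-1}(N-r-m'),\dots,\sB_{N-r}(-1),\sC_E\rangle .
\end{align*}
In particular $\sA_E\simeq\sB_E$ if $(a,b)$ is balanced and $r=na/2$.
\end{main}

Section~\ref{sec:prelim} collects the results we quote. The matrix
factorization is constructed in Section~\ref{sec:clifford}.
Theorems~\ref{thm:C} and~\ref{thm:B} are proved in
Sections~\ref{sec:simples} and~\ref{sec:lefschetz}, and
Theorems~\ref{thm:A} and~\ref{thm:D} in Section~\ref{sec:proofA}.
Section~\ref{sec:examples} spells out two unbalanced cases.

\section{Preliminaries}\label{sec:prelim}

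\subsection*{Homological projective duality}
Let $\sT$ be a smooth and proper $\PP$-linear category with a Lefschetz
decomposition $\sT=\langle\sT_0,\sT_1(1),\dots,\sT_{m-1}(m-1)\rangle$,
where $\sT_0\supseteq\sT_1\supseteq\cdots$ and $m<N$. Such a
decomposition is determined by its \emph{center} $\sT_0$, and the same
holds for decompositions with negative twists. Let
$\iota\colon\cH\to\PP\times\PP^\vee$ be the incidence divisor,
$\pi\colon\cH\to\PP$ the projection, and $\sT_\cH$ the base change of
$\sT$. Put
\[
 \sT^\natural=\{F\in\sT_\cH\mid \iota_*F\in\sT_0\boxtimes D^b(\PP^\vee)\}.
\]
The following is due to Kuznetsov~\cite{Kuz07} for varieties and to
Perry~\cite{Per} in this generality.

\begin{theorem}\label{thm:HPD}
The $\PP^\vee$-linear category $\sT^\natural$ has a Lefschetz
decomposition
$\langle\sT^\natural_{m'-1}(1-m'),\dots,\sT^\natural_0\rangle$. Its
center is the image of $\sT_0$ under the left adjoint of
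$\pi_*\colon\sT^\natural\to\sT$. The linear sections of $\sT$ and
$\sT^\natural$ have the semiorthogonal decompositions displayed in
Theorem~\ref{thm:D}, with $\sT$ and $\sT^\natural$ in place of $\sA$ and
$\sB$.
\end{theorem}

A Lefschetz category over $\PP^\vee$ is \emph{homologically projectively
dual} to $\sT$ if it has a $\PP^\vee$-linear equivalence with
$\sT^\natural$ which matches the centers.

\subsection*{The oscillator representation}
In this subsection $S$ may have any positive dimension $a$ and $Q$ any
even dimension $b\ge0$, with $a$ even if $\eps=-1$. We write $\fg'$ for
the Lie algebra of $G'$ and $L^\nu V$ for the Schur module of highest
weight $\nu$.

The Clifford algebra of $S\otimes Q$ is $\End\Delta$. We write $c(z)$
for the operator of $z\in S\otimes Q$, so that $c(z)^2=(z,z)$. For
$v\in V$ let $x_v\in K[X]\otimes S$ be evaluation at $v$. The map
$vv'\mapsto(x_v,x_{v'})$ makes $K[X]$ an $R$-algebra.

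Consider the tensor product of the Weyl algebra of $X$ and the Clifford
algebra. By Howe~\cite{How89}, its $G$-invariant (super)symmetrized
quadratic elements form an orthosymplectic Lie superalgebra $\fg$. The
even part of $\fg$ is $\mathfrak{sp}_{2n}\oplus\fg'$ if $\eps=1$ and
$\mathfrak{so}_{2n}\oplus\fg'$ if $\eps=-1$. Polynomial degree gives a
grading $\fg=\bigoplus_{i=-2}^2\fg_i$ with
\[
 \fg_0=\mathfrak{gl}(V)\oplus\fg',\qquad \fg_1=V\otimes Q,\qquad \fg_2=W .
\]
On $K[X]\otimes\Delta$ the space $W$ acts by multiplication, and
$v\otimes q$ acts by $c(x_v\otimes q)$. The algebra $\mathfrak{gl}(V)$
acts by its natural action plus $a/2$ times the trace. We put
$\fm=\fg_1\oplus\fg_2$. The only non-zero bracket in $\fm$ is
\begin{equation}\label{eq:bracket}
 [v\otimes q,\ v'\otimes q']=2(q,q')\,vv' .
\end{equation}
Thus the enveloping algebra of $\fm$ is a Clifford algebra over $R$.

The irreducible $G$-modules are labelled by partitions $\gamma$. We have
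$\gamma_1\le\max(1,w)$, where $w$ is the width of the module. For $Q=0$
we need the following classical result~\cite{KV,How89,How95}.

\begin{theorem}\label{thm:KV}
Let $Q=0$. The multiplicity space in $K[X]$ of the irreducible
$G$-module labelled $\gamma$ is either zero, or is generated over $\fg$
by a copy of $L^\gamma V$ which is annihilated by $\fg_{<0}$.
\end{theorem}

We also use the Harish-Chandra theorem for $\fg$~\cite{Ser,Gor}, in the
following form. Weights are written $(\xi\,|\,\eta)$, where
$\xi_1,\dots,\xi_n$ are the coordinates for $\mathfrak{gl}(V)$ and the
$\eta_j$ are those for $\fg'$.

\begin{theorem}\label{thm:HC}
Fix a Borel subalgebra of $\fg$, with Weyl vector $\rho$. For each
$k\ge1$ there is a central element of $U(\fg)$ which acts on every
highest weight module of highest weight $(\xi\,|\,\eta)-\rho$ by the
scalar $\sum_i\xi_i^{2k}-\sum_j\eta_j^{2k}$.
\end{theorem}

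\section{A Clifford action on the two resolutions}\label{sec:clifford}

We return to the values of $a$ and $b$ fixed in the Introduction. We
begin with a standard argument, which also recovers \eqref{eq:howe}.

\begin{lemma}\label{lem:generation}
The decomposition \eqref{eq:howe} holds. For $\alpha\in I$ the
$\fg$-module
\[
 M_\alpha=\Hom_G(S_\alpha,\,K[X]\otimes\Delta)
\]
is generated by its part of degree zero. This part is $Q_\alpha$, and it
is annihilated by $\fg_{<0}$.
\end{lemma}

\begin{proof}
Filter $\End\Delta$ by Clifford degree. The associated graded algebra of
$K[X]\otimes\End\Delta$ is $\Sym(V\otimes S)\otimes\Wedge(S\otimes Q)$.
The $G$-invariants in the tensor powers of $S$ are spanned by products
of copies of the form. So the invariants of this graded algebra are
generated by the quadratic ones, which are
$W\oplus(V\otimes Q)\oplus\fg'$. Since $G$ is reductive,
$(K[X]\otimes\End\Delta)^G$ is generated by $\fm$ and $\fg'$.

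In particular $(\End\Delta)^G$ is generated by $\fg'$, and the double
commutant theorem gives \eqref{eq:howe}. Now fix a $G$-embedding
$i\colon S_\alpha\to\Delta$. Any $f\in M_\alpha$ extends by zero on a
$G$-stable complement to an element
$u\in(K[X]\otimes\End\Delta)^G$, and then $f=u\circ i$. So $i$ generates
$M_\alpha$. Finally, $\fg_{<0}$ lowers the polynomial degree.
\end{proof}

\begin{lemma}\label{lem:width}
The weights of $S_\lambda$ have coordinates in $\ZZ$, and those of
$Q_\lambda$ have coordinates in $\frac a2+\ZZ$. The widths of
$S_\lambda$ and $Q_\lambda$ are at most $b/2$ and $a/2$. If $S_\lambda$
has width $b/2$, then $a\ge2$ and $Q_\lambda$ has width at most
$\frac a2-1$.
\end{lemma}

\begin{proof}
Take a weight basis $s_{\pm i}$ of $S$, with one more vector $s_0$ if
$a$ is odd, and a weight basis $l_j$ of $L$. Then $\Delta$ has a weight
basis indexed by the subsets $J$ of the set of vectors $s\otimes l_j$.
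The $i$-th coordinate for $G$ is
\[
 \#\{j\mid s_i\otimes l_j\in J\}-\#\{j\mid s_{-i}\otimes l_j\in J\},
\]
and the $j$-th coordinate for $G'$ is
$\#\{s\mid s\otimes l_j\in J\}-\frac a2$. This gives the first two
statements. If the $i$-th coordinate for $G$ is $\pm b/2$, then for every
$j$ exactly one of $s_{\pm i}\otimes l_j$ lies in $J$. In that case no
coordinate for $G'$ equals $\pm a/2$.
\end{proof}

The element $-1\in G$ acts on $S_\lambda$ by $(-1)^{|\lambda|}$. Since
$b$ is even, $-1\in\mathrm{GL}(Q)$ lifts to a central element of $G'$.
This element anticommutes with every $c(z)$, so it acts on $\Delta$ as a
scalar multiple of the parity operator. It follows that
\[
 e_\lambda A_te_\mu=0=e_\lambda B_te_\mu
 \qquad\text{unless}\qquad 2t\equiv|\lambda|+|\mu|\pmod 2 .
\]
We have $A_0=B_0=K^I$, and $A$ and $B$ are finite modules over $R$ and
$R'$.

Let $\gr A$ be the category of finitely generated $\frac12\ZZ$-graded
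left $A$-modules $M$ such that $e_\lambda M_t=0$ unless
$2t\equiv|\lambda|$. Its indecomposable projectives are the modules
\[
 P_\lambda(t)=Ae_\lambda(t),\qquad t\in\tfrac{|\lambda|}2+\ZZ .
\]
We define $\cA$ to be the sheaf associated with the $\ZZ$-graded
$R$-algebra whose part of degree $k$ is
$\bigoplus_{\lambda,\mu}e_\lambda A_{k+(|\mu|-|\lambda|)/2}\,e_\mu$.
Coherent left $\cA$-modules then form the quotient of $\gr A$ by the
modules of finite length. The sheaf $\cB$ and the category $\gr B$ are
defined in the same way, using right modules for $\gr B$.

Let $v_i$ and $v_i^*$ be dual bases of $V$ and $V^\vee$. Define
$y_{v^*}\in K[Y]\otimes Q$ and the map $R'\to K[Y]$ as we did for $X$.
Here $W^\vee$ is identified with $\Sym^2V^\vee$ or $\Wedge^2V^\vee$ in
such a way that the canonical element of $W\otimes W^\vee$ is
\[
 \omega=\sum_kf_k\otimes g_k=\sum_{i,j}v_iv_j\otimes v_i^*v_j^*,
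\]
for dual bases $f_k$ of $W$ and $g_k$ of $W^\vee$. Thus $\omega$ is the
equation of $\cH$. It is a non-zero polynomial on $X\times Y$, so it is
a non-zerodivisor on $A\otimes B$. Similarly it is a non-zerodivisor on
$A\otimes R'$.

Put $e=\sum_\lambda e_\lambda\otimes e_\lambda$. By \eqref{eq:howe} we
have $e(A\otimes B)e=(K[X\times Y]\otimes\End\Delta)^{G\times G'}$.
Clifford multiplication therefore defines an element
\begin{equation}\label{eq:D}
 D=\sum_ic(x_{v_i}\otimes y_{v_i^*})\in e(A_{1/2}\otimes B_{1/2})e,
 \qquad D^2=\omega e .
\end{equation}

\section{Resolutions of the simples}\label{sec:simples}

For the first lemma we again allow arbitrary $a$ and $b$, as in
Section~\ref{sec:prelim}. Put
\[
 \kappa=\tfrac12(a+b+1-\eps).
\]
For a partition $\nu$ with at most $n$ rows and an irreducible
$G'$-module $U$, let $F(\nu,U)$ be the $\fg_0$-module
$L^\nu V\otimes U$, with the action of $\mathfrak{gl}(V)$ shifted by
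$a/2$ times the trace. Let $\eta(U)$ be the sum of the highest weight of
$U$ and the Weyl vector of $\fg'$.

\begin{lemma}\label{lem:CO}
Let $M$ be a $\fg$-module generated by a copy of $F(\gamma,U)$ which is
annihilated by $\fg_{<0}$. Suppose that $F(\nu,U')$ occurs in
$H_*(\fm,M)$. Let $w\ge\max(\gamma_1,\,n+1-2\kappa)$, and assume that
all coordinates of $\eta(U)$ and $\eta(U')$ have absolute value at most
$w+\kappa-1$. Then $\nu_1\le w$.
\end{lemma}

\begin{proof}
We recall the argument of Casselman and Osborne~\cite{CO}. By the
Poincar\'e--Birkhoff--Witt theorem, a central element $z\in U(\fg)$ can
be written as $z_0+z'$, with $z_0$ central in $U(\fg_0)$ and
$z'\in\fm U(\fg)\cap U(\fg)\fg_{<0}$. For every $\fg$-module $M'$ the
elements $z$ and $z_0$ act in the same way on
$H_0(\fm,M')=M'/\fm M'$. Free $U(\fg)$-modules are free over $U(\fm)$.
So by dimension shifting $z$ and $z_0$ act in the same way on every
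$H_i(\fm,M')$. On $M$ itself, $z$ acts by the scalar by which $z_0$ acts
on $F(\gamma,U)$. Hence $z_0$ acts by the same scalar on $F(\gamma,U)$
and on $F(\nu,U')$.

The scalar by which $z_0$ acts on $F(\nu,U')$ is the value of $z$ on the
module induced from $\fg_{\le0}$. That module has a highest weight for
the Borel subalgebra spanned by $\fg_{<0}$ and a Borel subalgebra of
$\fg_0$. The weights of $W$ add up to $(n+\eps)(1,\dots,1)$, and those
of the odd space $V\otimes Q$ add up to $b(1,\dots,1)$. So the highest
weight plus $\rho$ is $(\xi\,|\,\eta(U'))$, with
\[
 \xi_i=\nu_i+\frac a2+\Bigl(\frac{n+1}2-i\Bigr)-\frac{n+\eps}2+\frac b2
 =\nu_i+\kappa-i .
\]
Theorem~\ref{thm:HC} now gives, for all $k\ge1$,
\[
 \sum_i(\nu_i+\kappa-i)^{2k}
 =\sum_i(\gamma_i+\kappa-i)^{2k}+\sum_j\eta_j(U')^{2k}-\sum_j\eta_j(U)^{2k}.
\]
By the assumption on $w$, each $\gamma_i+\kappa-i$ has absolute value at
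most $w+\kappa-1$. So the right-hand side is
$O\bigl((w+\kappa-1)^{2k}\bigr)$. Letting $k\to\infty$ gives
$\nu_1+\kappa-1\le w+\kappa-1$.
\end{proof}

We apply the lemma twice. The first application has $Q=0$ and bounds the
syzygies of $A$ and $B$ over the polynomial rings.

\begin{prop}\label{prop:bounds}
The space $\Tor^R_*(e_\lambda Ae_\mu,K)$ lies in degrees at most
$\min(\ell'_\lambda,\ell'_\mu)$. The space
$\Tor^{R'}_*(e_\lambda Be_\mu,K)$ lies in degrees at most
$\min(\ell_\lambda,\ell_\mu)$.
\end{prop}

\begin{proof}
Let $U$ be a $G$-module of width at most $w$, where
$w\ge\max(1,n+\eps-a)$. We claim that
\begin{equation}\label{eq:bound}
 \Tor^R_*\bigl((K[X]\otimes U)^G,K\bigr)
 \text{ lies in degrees at most }nw/2 .
\end{equation}
We may assume that $U$ is irreducible, so that its label satisfies
$\gamma_1\le w$. Use Lemma~\ref{lem:CO} with $Q=0$, which is allowed by
Theorem~\ref{thm:KV}. Then $\fm=W$ is abelian, its homology is
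$\Tor^R(-,K)$, and $n+1-2\kappa=n+\eps-a$. So every $L^\nu V$ in the
$\Tor$ has $\nu_1\le w$. Since $\nu$ has at most $n$ rows, its degree
$|\nu|/2$ is at most $nw/2$. This proves the claim.

Now let $w=2\ell'_\lambda/n$. This equals $b-1$ if $(a,b)$ is unbalanced
and $\lambda$ is not short, and equals $b$ otherwise. In each case
$w\ge\max(1,n+\eps-a)$, and $\Hom(S_\mu,S_\lambda)$ has width at most
$w$ by Lemma~\ref{lem:width}. So \eqref{eq:bound} gives the bound
$\ell'_\lambda$. The bound $\ell'_\mu$ is obtained in the same way.

For $B$ we use \eqref{eq:bound} with $(V^\vee,Q)$ in place of $(V,S)$,
and with $w=2\ell_\lambda/n$. This equals $a-1$ if $\lambda$ is short
and $a$ otherwise. Again $w\ge\max(1,n+\eps-b)$, and
$\Hom(Q_\mu,Q_\lambda)$ has width at most $w$ by Lemma~\ref{lem:width}.
If $\eps=1$, then $\Hom(Q_\mu,Q_\lambda)$ is a representation of
$\mathrm{SO}(Q)$. We replace it by the induced representation of
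$\mathrm O(Q)$, which has the same width and the same module of
covariants.
\end{proof}

For the second application let $B^\vee$ be the graded dual of $B$, with
its natural bimodule structure, and set
\[
 C=\Wedge W\otimes e(A\otimes B^\vee)
 =\bigoplus_\lambda\Wedge W\otimes e_\lambda A\otimes(Be_\lambda)^\vee .
\]
Let $\theta_k$ be exterior multiplication by $f_k$, and let $\iota_k$ be
contraction with $g_k$. On the summand of $C$ involving $\Wedge^pW$ put
\begin{equation}\label{eq:diff}
 \partial=(-1)^pD+\sum_k(f_k\iota_k-g_k\theta_k).
\end{equation}
Here $D$, $f_k$ and $g_k$ act on $A\otimes B^\vee$ from the left. Then
$\partial^2=0$ by \eqref{eq:D}. Give
$\Wedge^pW\otimes A_t\otimes(B_u)^\vee$ the internal degree $p+t+u$ and
the homological degree $p+2u$. The differential preserves the first and
lowers the second by one. It commutes with the right actions of $A$ and
$B$.

\begin{prop}\label{prop:exact}
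The complex $C$ is exact in positive internal degrees. In internal
degree zero it is $K^I$.
\end{prop}

\begin{proof}
The second statement is clear. For the first, fix $\alpha,\beta\in I$.
The graded dual of $K[Y]$ is $\Sym(V\otimes Q)$, on which linear
functions act as derivations. By \eqref{eq:howe},
\[
 C(e_\alpha\otimes e_\beta)=
 \Hom_{G'}\bigl(Q_\beta,\ \Wedge W\otimes\Sym(V\otimes Q)\otimes M_\alpha\bigr).
\]
Let $\zeta_r$ be a basis of $\fg_1=V\otimes Q$, and let $\partial_r$ be
the corresponding derivations of $\Sym\fg_1$. By \eqref{eq:D} and
\eqref{eq:bracket} we have
\[
 D=\sum_r\partial_r\otimes\zeta_r,\qquad
 \sum_kg_k\theta_k=\frac12\sum_{r,s}[\zeta_r,\zeta_s]\wedge\partial_r\partial_s .
\]
So \eqref{eq:diff} is the Chevalley--Eilenberg differential of the Lie
superalgebra $\fm$ with coefficients in $M_\alpha$. The homology of
$C(e_\alpha\otimes e_\beta)$ is therefore
$\Hom_{G'}(Q_\beta,H_*(\fm,M_\alpha))$.

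Suppose that $F(\nu,Q_\beta)$ occurs in $H_*(\fm,M_\alpha)$. Its
internal degree is $|\nu|/2$. We apply Lemma~\ref{lem:CO} with
$\gamma=0$ and $w=0$, using Lemma~\ref{lem:generation}. The condition on
$w$ holds because
\[
 n+1-2\kappa=n+\eps-a-b\le0 .
\]
The coordinates of the Weyl vector of $\fg'$ have absolute value at most
$(b-1-\eps)/2$. By Lemma~\ref{lem:width}, those of $\eta(Q_\alpha)$ and
$\eta(Q_\beta)$ have absolute value at most
$(a+b-1-\eps)/2=\kappa-1$. Hence $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Proposition~\ref{prop:exact}, the complex $C(1\otimes e_\beta)$ is a
projective resolution of the right $A$-module $\Sigma_\beta$. Tensoring
it with $\Sigma_\alpha$ leaves
$\Wedge W\otimes(e_\beta Be_\alpha)^\vee$, with differential
$-\sum g_k\theta_k$. This is the graded dual of the Koszul complex which
computes $\Tor^{R'}(e_\beta Be_\alpha,K)$. The first isomorphism
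follows.

The graded dual of $C(e_\alpha\otimes1)$ is
$\bigoplus_\lambda\Wedge W^\vee\otimes(e_\lambda Ae_\alpha)^\vee\otimes Be_\lambda$.
Give it the homological degree $p+2t$, where $t$ is the degree in $A$.
It is then a projective resolution of the left $B$-module
$\Sigma_\alpha$, and the second isomorphism follows in the same way. The
vanishing statements are Proposition~\ref{prop:bounds}.
\end{proof}

For completeness we record in what sense $\cA$ and $\cB$ are
resolutions; compare~\cite{SVdB}.

\begin{prop}\label{prop:resolution}
The algebras $A$ and $B$ have finite global dimension. The sheaves $\cA$
and $\cB$ are Azumaya algebras over the open subsets of $Z_a$ and $Z'_b$
where the form has maximal rank. The sheaf $\cA$ has an idempotent $e_0$
with $e_0\cA e_0=\cO_{Z_a}$. If $\eps=-1$, the same is true of $\cB$ on
$Z'_b$.
\end{prop}

\begin{proof}
The $\Tor$ spaces in Theorem~\ref{thm:C} are finite-dimensional, which
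gives the first statement. Over the locus of maximal rank, Witt's
theorem shows that $X\to X/\!\!/G$ is a $G$-torsor, and that
$Y\to Y/\!\!/G'$ is a torsor under the image of $G'$ in
$\mathrm{GL}(Q)$. So $\cA$ and $\cB$ are matrix algebras locally in the
\'etale topology there. The idempotent $e_0$ belongs to the trivial
$G$-module $\Wedge^0(S\otimes L)$. For $\eps=-1$ the roles of $S$ and
$Q$ in the spinor module can be exchanged.
\end{proof}

\section{Lefschetz decompositions}\label{sec:lefschetz}

Note that $\ell_\lambda\ge1$ and $\ell'_\lambda\ge1$ for all $\lambda$.

\begin{lemma}\label{lem:vanishing}
If $t'-t>-\ell_\lambda$, then $\RHom_\sA(P_\lambda(t),P_\mu(t'))$ equals
$e_\lambda A_{t'-t}\,e_\mu$, placed in cohomological degree zero.
\end{lemma}

\begin{proof}
This complex is the cohomology on $\PP$ of the sheaf associated with the
$R$-module $e_\lambda Ae_\mu(t'-t)$. So it suffices to show that the
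local cohomology of $e_\lambda Ae_\mu$ at $R_{>0}$ vanishes in degrees
greater than $-\ell_\lambda$. By Proposition~\ref{prop:bounds}, the
minimal free resolution of $e_\lambda Ae_\mu$ involves only modules
$R(-j)$ with $j\le\ell'_\lambda$. Their local cohomology lies in degrees
at most $\ell'_\lambda-N=-\ell_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $P_\lambda(t)$ and $P_\mu(t')$ belong to the collection. Then
$t'-t>-\ell_\lambda$, so Lemma~\ref{lem:vanishing} applies. Since $A$ is
non-negatively graded with $A_0=K^I$, the collection is strong and
exceptional when it is ordered by $t$.

Let $\sA'$ be the triangulated subcategory generated by the collection.
By Theorem~\ref{thm:C}, the minimal projective resolution of the left
module $\Sigma_\lambda$ is finite. It begins with $Ae_\lambda$, and its
other terms are sums of modules $Ae_\mu(-j)$ with
$0<j\le\ell_\lambda$. The twists of this resolution are acyclic in
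$\sA$. So for $t\ge\ell_\lambda$ the object $P_\lambda(t)$ lies in the
subcategory generated by the $P_\mu(t')$ with $0\le t'<t$. By induction,
$\sA'$ contains every $P_\lambda(t)$ with $t\ge0$. The Koszul complex on
$\PP$ then shows that it contains those with $t<0$ as well. Since $A$
has finite global dimension, $\sA'=\sA$.

Theorem~\ref{thm:C} and Proposition~\ref{prop:bounds} are symmetric in
$A$ and $B$. So the objects $Be_\lambda(t)$ with
$0\le t<\ell'_\lambda$ form a full strong exceptional collection of left
$\cB$-modules. Dualizing into $\cB$ gives the stated collection in
$\sB$.

The blocks $\sA_k(k)$ and $\sB_k(-k)$ collect the objects with
$t\in\{k,k+\frac12\}$. The lengths are less than $N$ because
$\ell_\lambda,\ell'_\lambda\le N-1$. In the balanced case
$\ell'_\lambda=nb/2$ is an integer independent of $\lambda$, and hence
so is $\ell_\lambda$.
\end{proof}

In particular $\sA$ and $\sB$ are smooth and proper.

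\section{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

We first replace $\PP^\vee$ by its affine cone. Over the vertex of the
cone the functor we want can be computed from the complex $C$, and
Nakayama's lemma then determines it everywhere.

Let $\sD$ be the bounded derived category of coherent graded left
modules over the sheaf of graded algebras $(\cA\otimes R')/(\omega)$ on
$\PP$. We call the grading that comes from $R'$ the \emph{weight}.
Locally on $\PP$ this sheaf is a polynomial algebra over $\cA$ in $N-1$
variables, so it has finite global dimension. An object $F\in\sD$ has
weight components $F_d\in\sA$, which vanish for $d\ll0$. Call $F$
\emph{torsion} if they also vanish for $d\gg0$. The quotient of $\sD$ by
the torsion objects is $\sA_\cH$. Let $z_*\colon\sA\to\sD$ be the
functor which places a complex in weight zero and lets $R'_{>0}$ act by
zero. Put
\[
 \sN=\{F\in\sD\mid F_d\in\sA_0\text{ for all }d\}.
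\]

For $j\in\ZZ$ define
\[
 \cK^j=\bigoplus_{|\lambda|\equiv j\ (\mathrm{mod}\ 2)}
 Ae_\lambda(\tfrac j2)\otimes Be_\lambda(\tfrac j2).
\]
Right multiplication by $D$ gives maps $\cK^j\to\cK^{j+1}$ of bidegree
zero. The composite of two consecutive maps is $\omega$, so they are
injective. The module
\[
 \cE=\cok(\cK^0\to\cK^1)
\]
is annihilated by $\omega$. After sheafifying on $\PP$, it defines an
$R'$-linear functor
\[
 \tPhi\colon D^b(\gr B)\to\sD,\qquad \tPhi(M)=M\otimes^{\mathbf L}_B\cE .
\]
The $\cK^j$ are projective over $B$. So, as a complex of
$\cA\otimes R'$-modules,
\begin{equation}\label{eq:cone}
 \tPhi(M)=\cone\Bigl(\bigoplus_{|\lambda|=0}P_\lambda(0)\otimes Me_\lambda
 \longrightarrow
 \bigoplus_{|\lambda|=1}P_\lambda(\tfrac12)\otimes Me_\lambda(\tfrac12)\Bigr).
\end{equation}
Thus $\tPhi$ takes values in $\sN$. It has the $R'$-linear right adjoint
\[
 \tPsi(F)=\bigoplus_{\beta,t}\RHom_\sD\bigl(e_\beta\cE(0,-t),F\bigr),
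\]
where $t\in\frac{|\beta|}2+\ZZ$. The cohomology of $\tPsi(F)$ is bounded
and finitely generated over $R'$, because $\cE$ is perfect and $\PP$ is
proper.

If $\Sigma$ is a simple object of $\gr B$ at the idempotent $e_\alpha$,
then \eqref{eq:cone} is concentrated in a single weight. So, up to a
shift of weight determined by the degree of $\Sigma$,
\begin{equation}\label{eq:simple}
 \tPhi(\Sigma)\cong z_*P_\alpha(\tfrac{|\alpha|}2)\,[1-|\alpha|].
\end{equation}
Every weight arises in this way.

\begin{lemma}\label{lem:onedim}
The total cohomology of $\tPsi\bigl(z_*P_\alpha(\frac{|\alpha|}2)\bigr)$
is one-dimensional.
\end{lemma}

\begin{proof}
Since the maps $D$ are injective with square $\omega$, the complex
\[
 \cdots\to\cK^{-1}/\omega\to\cK^0/\omega\to\cK^1/\omega
\]
is a resolution of $\cE$. We resolve its terms in turn. Consider
\[
 \cK^j\otimes\Wedge^pW^\vee\otimes R'
\]
as an $A\otimes R'$-module, with $R'$ acting on the last factor. Write
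$g_k$ for this action and $g_k^B$ for the action on $\cK^j$ through $B$.
Let $\theta'_k$ and $\iota'_k$ be multiplication by $g_k$ and
contraction with $f_k$ on $\Wedge W^\vee$. Put
\[
 \delta=\sum_k(g_k-g_k^B)\iota'_k,\qquad
 \sigma=\sum_kf_k\theta'_k,\qquad
 \partial'=(-1)^pD+\delta+\sigma .
\]
The three summands of $\partial'$ change $(j,p)$ by $(1,0)$, $(0,-1)$
and $(2,1)$. We have $D^2=\sum f_kg_k^B$ and
$\delta\sigma+\sigma\delta=\sum f_k(g_k-g_k^B)$. Hence
$\partial'^2=\omega$.

Reduce modulo $\omega$ and pass to the quotient by the terms with $j>1$.
This gives a bounded above complex $\cF$, in which the term $(j,p)$ has
degree $j-p-1$. For fixed $j$, the differential $\delta$ is that of the
Koszul resolution of $\cK^j$. It remains a resolution modulo the
non-zerodivisor $\omega$. The augmentations combine to a chain map from
$\cF$ to the complex $(\cK^j/\omega)_{j\le1}$, and filtering by $j$
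shows that this map is a quasi-isomorphism. So $\cF$ resolves $\cE$.

The terms of $\cF$ are direct sums of modules
$(P_\lambda(\frac j2)\otimes R')/\omega$ with $j\le1$, indexed by bases
of $Be_\lambda\otimes\Wedge^pW^\vee$. Only finitely many of these
summands are generated in any given weight. We have
$(|\alpha|-j)/2\ge-\frac12>-\ell_\lambda$. So Lemma~\ref{lem:vanishing}
gives
\[
 \RHom_\sA\bigl(P_\lambda(\tfrac j2),P_\alpha(\tfrac{|\alpha|}2)\bigr)
 =e_\lambda A_{(|\alpha|-j)/2}\,e_\alpha .
\]
As $j$ runs over the integers at most $1$, every graded piece of
$e_\lambda Ae_\alpha$ occurs exactly once. Therefore
$\tPsi(z_*P_\alpha(\frac{|\alpha|}2))$ is computed by the space
\[
 \bigoplus_\lambda\Wedge W\otimes e_\lambda Ae_\alpha\otimes(Be_\lambda)^\vee
 =C(e_\alpha\otimes1)
\]
with the transpose of $\partial'$. The $g_k$ act by zero on the target,
so this transpose is \eqref{eq:diff}. Now apply
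Proposition~\ref{prop:exact}.
\end{proof}

\begin{prop}\label{prop:cone}
The functor $\tPhi$ is an equivalence $D^b(\gr B)\to\sN$.
\end{prop}

\begin{proof}
Let $\Sigma$ be simple. By \eqref{eq:simple} and
Lemma~\ref{lem:onedim}, we have $\tPsi\tPhi(\Sigma)\cong\Sigma'[k]$ for
some simple $\Sigma'$ and some integer $k$. The triangle identity of the
adjunction makes $\tPhi(\Sigma)$ a direct summand of
$\tPhi(\Sigma')[k]$, and shows that the unit is non-zero. By
\eqref{eq:simple} this forces $\Sigma'=\Sigma$ and $k=0$. So the unit
$M\to\tPsi\tPhi(M)$ is an isomorphism for simple $M$. It is then an
isomorphism whenever $M$ has cohomology of finite length.

Let $\mathrm{Kos}$ be the Koszul complex over $R'$ on $g_1,\dots,g_N$.
Both functors commute with $-\otimes\mathrm{Kos}$. This operation kills
no non-zero object of $D^b(\gr B)$ or of $\sD$, because it preserves the
lowest non-zero graded component. For any $M$, the complex
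$M\otimes\mathrm{Kos}$ has cohomology of finite length. So the cone of
the unit of $M$ is killed by $-\otimes\mathrm{Kos}$, and is therefore
zero. Thus $\tPhi$ is fully faithful.

Next let $F\in\sN$ be torsion. The subcomplexes $F_{\ge d}$ give a
finite filtration of $F$, whose quotients are weight shifts of the
objects $z_*F_d$. Since $F_d\in\sA_0$, it follows from
\eqref{eq:simple} that $F$ lies in the image of $\tPhi$.

Finally let $F\in\sN$ be arbitrary, and let $F'$ be the cone of the
counit $\tPhi\tPsi(F)\to F$. Then $F'\in\sN$ and $\tPsi(F')=0$. The
object $F'\otimes\mathrm{Kos}$ is torsion and lies in $\sN$, so it is in
the image of $\tPhi$. It is also killed by $\tPsi$. Hence it is zero,
and so is $F'$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:D}]
The functors $\tPhi$ and $\tPsi$ take complexes with cohomology of
finite length to torsion objects and conversely. So they induce an
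adjoint pair on the quotient categories, and its unit is again an
isomorphism. We obtain a fully faithful functor
\[
 \Phi\colon\sB\to\sA_\cH .
\]
It is $\PP^\vee$-linear, since it is given by the kernel $\cE$. By
\eqref{eq:cone} its image lies in $\sA^\natural$.

Conversely, let $F\in\sA^\natural$, and form
\[
 \widetilde F=\bigoplus_{d\ge0}\mathbf R\pi_*\bigl(F\otimes\cO_{\PP^\vee}(d)\bigr).
\]
This is the part of non-negative weight of the derived direct image of
$F$ from the punctured cone. By Serre's finiteness theorem it is an
object of $\sD$, and its image in $\sA_\cH$ is $F$. Since
$\iota_*F\in\sA_0\boxtimes D^b(\PP^\vee)$, every weight component of
$\widetilde F$ lies in $\sA_0$. So $\widetilde F\in\sN$, and
Proposition~\ref{prop:cone} shows that $F$ is in the image of $\Phi$.
Thus $\Phi\colon\sB\to\sA^\natural$ is an equivalence.

It remains to compare the centers. Let $M\in\sB$. By
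Theorem~\ref{thm:HPD}, the object $\Phi(M)$ is right orthogonal to
$\sA^\natural_0$ if and only if $\pi_*\Phi(M)$ is right orthogonal to
$\sA_0$. By \eqref{eq:cone}, the object $\pi_*\Phi(M)$ lies in $\sA_0$.
Its components along the exceptional objects
$P_\lambda(\frac{|\lambda|}2)$ are, up to shift,
\[
 \mathbf R\Gamma\bigl(\PP^\vee,Me_\lambda(\tfrac{|\lambda|}2)\bigr)
 =\RHom_\sB\bigl(e_\lambda B(-\tfrac{|\lambda|}2),M\bigr).
\]
So the condition holds if and only if $M$ is right orthogonal to
$\sB_0$. The admissible subcategories $\Phi(\sB_0)$ and
$\sA^\natural_0$ therefore have the same right orthogonal, and so they
coincide. This proves Theorem~\ref{thm:A}. Theorem~\ref{thm:D} now
follows from Theorem~\ref{thm:HPD}.
\end{proof}

\section{The case of matrices of rank two}\label{sec:examples}

We end with two unbalanced cases, in which $\sA$ is a familiar category
and the role of the short index can be seen.

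\begin{example}
Let $\eps=-1$, $n=2h$ and $a=2$. Then $Z_2=\Grass(2,n)$ and every form
in it has maximal rank. So $\sA=D^b(\Grass(2,n))$ by
Proposition~\ref{prop:resolution}. We have $b=n-2$, and $Z'_b$ is the
Pfaffian hypersurface of degree $h$. The $S_\lambda$ are the modules
$\Sym^iS$ with $0\le i\le h-1$, and only the last one is short. So $\sA$
has $h$ blocks of size $h$ followed by $h$ blocks of size $h-1$. The
category $\sB$ has $N-n$ blocks of size $h$ and $h$ further blocks of
size one.

For general $E$ of dimension $n$, the linear section of the Grassmannian
is a smooth variety of dimension $n-4$ with trivial canonical bundle.
Theorem~\ref{thm:D} embeds its derived category in $\sB_E$, with a
complement generated by $h$ exceptional objects. For $n=6$ this is
Kuznetsov's decomposition of the derived category of a Pfaffian cubic
fourfold~\cite{Kuz06}.
\end{example}

\begin{example}
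Let $\eps=1$, $n=4$ and $a=2$, so that $b=4$ and $N=10$. Here $Z_2$ is
the symmetric square of $\PP^3$, and $Z'_4$ is the double cover of
$\PP^9$ branched along the determinantal quartic. Let $U_i$ be the
two-dimensional representation of $\mathrm O(S)$ of width $i$, and let
$\Wedge^2_\pm Q$ be the two summands of $\Wedge^2Q$. With a suitable
choice of signs,
\[
 \Delta=(K\otimes\Wedge^2_+Q)\oplus(\det\otimes\Wedge^2_-Q)
 \oplus(U_1\otimes Q)\oplus(U_2\otimes K).
\]
Only the last summand is short. So $\ell=(4,4,4,2)$ and
$\ell'=(6,6,6,8)$. The blocks of $\sA$ have sizes $4,4,3,3$, and those
of $\sB$ have sizes $4,4,4,4,4,4,1,1$.

For general $E$ of dimension $4$, the section of $Z_2$ is the Enriques
surface of Reye, and the section of $Z'_4$ is a double solid branched
along a quartic symmetroid. Theorem~\ref{thm:D} says that $\sB_E$ is
generated by the derived category of the surface and two exceptional
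objects; compare~\cite{HT2,Ren}.
\end{example}

\end{document}
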